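# Stationary measures of random diffeomorphisms are absolutely continuous on submanifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brown, Eskin, Filip and Rodriguez Hertz proved that an ergodic stationary measure with no invariant subbundle of negative degree is invariant, and is smooth along stable and unstable manifolds. We show that, under a nondegeneracy condition on the Lyapunov exponents, such a measure is absolutely continuous on a smooth immersed submanifold. No uniform expansion and no uniform spectral gap is assumed, and zero exponents are allowed for symmetric walks. This proves their conjecture on symplectic random walks, with a submanifold that we do not show to be closed.

## 1. Introduction

The theorems of Ratner and of Benoist–Quint identify certain measures on homogeneous spaces as volumes on submanifolds. For random diffeomorphisms, [BEFRH25] describes the conditional measures along stable and unstable manifolds. It leaves open whether these fit together into a submanifold carrying the measure. This paper shows that they do.

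### 1.1. Random dynamics

Let $Q$ be a closed connected manifold and $\mu$ a finitely supported probability measure on $\mathrm{Diff}^\infty(Q)$. Let $\Gamma$ be the group generated by its support, and let $\nu$ be an ergodic $\mu$-stationary measure.

A measurable subbundle $V\subset TQ$ is *invariant* if $Df\,V(x)=V(fx)$ for all $f\in\operatorname{supp}\mu$ and $\nu$-a.e. $x$. Its *degree* is the sum of its Lyapunov exponents. An invariant subbundle of negative degree is called *negative*.

Suppose $TQ$ has no negative subbundle. By [BEFRH25], the conditional measures of $\nu$ on stable manifolds are then smooth measures on submanifolds. As the random trajectory varies, the tangent spaces of these submanifolds span an invariant subbundle $\mathcal Z$. We put
$$k=\operatorname{rank}\mathcal Z,\qquad \mathcal N=TQ/\mathcal Z .$$

**Definition 1.1.1.** We call $\nu$ a *submanifold measure* if it is absolutely continuous with respect to the Riemannian volume of an injectively immersed $C^\infty$ submanifold $M\subset Q$. The manifold $M$ may have countably many components.

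**Theorem 1.1.2.** *Suppose that $TQ$ has no negative subbundle, and that one of the following holds:*

- (a) *$\nu$ has no zero Lyapunov exponent;*
- (b) *every nonzero invariant subbundle of $\mathcal N$ has both a positive and a negative exponent.*

*Then $\nu$ is a submanifold measure. The manifold $M$ has dimension $k$ and is tangent to $\mathcal Z$ at $\nu$-a.e. point.*

**Remark 1.1.3** (On the hypotheses). Some condition on zero exponents is needed. Let a nonabelian free subgroup of $\mathrm{SL}(2,\mathbb Z)$ act linearly on $\mathbb T^2$. Let it act on the circle through a homomorphism onto $\mathbb Z$, generated by a smooth diffeomorphism with a singular atomless ergodic measure. For symmetric $\mu$, the product of this measure with Lebesgue measure has no negative subbundle. It is not a submanifold measure.

### 1.2. Symplectic random walks

Let $(Q,\varpi)$ be symplectic and let $\Gamma$ preserve $\varpi$. The measure $\mu$ is *uniformly expanding on isotropic subspaces* if there are $N$ and $c>0$ such that
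$$\int \log \operatorname{Jac}(Df|_L)\,d\mu^{(N)}(f)>c$$
for every nonzero isotropic $L\subset T_xQ$ and every $x$. It is conjectured in [BEFRH25, §1.1] that a stationary measure of such a walk with no zero exponents is an invariant measure on a smooth submanifold.

**Theorem 1.2.1.** *Let $\mu$ be uniformly expanding on isotropic subspaces, and let $\nu$ be an ergodic stationary measure. Suppose that $\nu$ has no zero exponent, or that $\mu$ is symmetric. Then there is an injectively immersed $C^\infty$ symplectic submanifold $M$ such that $\nu$ is a constant multiple of the symplectic volume of $M$, restricted to a measurable subset that is $\Gamma$-invariant up to null sets.*

### 1.3. Invariant measures of group actions

For symmetric walks and invariant measures, the hypothesis on negative subbundles holds automatically. A *subquotient* of $TQ$ is a quotient of one invariant subbundle by another.

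**Theorem 1.3.1.** *Let $\Gamma\subset\mathrm{Diff}^\infty(Q)$ be finitely generated, and let $\mu$ be a finitely supported symmetric measure generating it. Let $\nu$ be an ergodic $\Gamma$-invariant measure. If no nonzero subquotient of $TQ$ has all of its exponents equal to zero, then $\nu$ is a submanifold measure.*

**Theorem 1.3.2.** *Let $\mathrm{SL}(2,\mathbb R)$ act smoothly on $Q$, preserving an ergodic measure $\nu$. Suppose no nonzero $\mathrm{SL}(2,\mathbb R)$-invariant subquotient of $TQ$ has all of its exponents for the diagonal flow equal to zero. Then $\nu$ is a submanifold measure.*

### 1.4. Outline and general remarks

**1.4.1. Previous results.** The homogeneous model is due to Benoist and Quint [BQ11, BQ13]. Eskin and Mirzakhani [EM18] pass from conditional measures to submanifolds in strata of translation surfaces, using the affine structure there. Real surfaces were treated by Brown and Rodriguez Hertz [BRH17] and Chung [Chu20], and complex surfaces by Cantat and Dujardin [CD23].

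In general dimension, [BEFRH25] treats hyperbolic measures when uniform expansion forces $k\in\{0,\dim Q\}$. Zero exponents have since been allowed by Bénard and Zhang [BZ26] and by Brown, Eskin, Filip and Rodriguez Hertz [BEFRH26]. Both assume uniform gaps in the spectrum, as does the ergodicity theorem of DeWitt, Dolgopyat and Zhang [DDZ26]. These works do not address intermediate values of $k$.

**1.4.2. What is not proved.** We do not show that $M$ can be taken closed, nor that the density of $\nu$ is smooth. In Theorem 1.2.1 the subset of $M$ carrying $\nu$ is only shown to be measurable. So the conjecture is proved with "submanifold" meaning immersed submanifold. The stronger statement, with $M$ compact, is not proved here.

**1.4.3. The argument.** We start from the main theorem of [BEFRH25]. A normal vector is exponentially unlikely to be nearly stable. We combine this with sliding points along leaves to show that nearby pairs of points displaced transversally to $\mathcal Z$ are polynomially rare. This is a nonuniform version, for pairs of sheets, of the Margulis function argument of [BQ11].

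In §4 this principle shows that $\nu$ has dimension at most $k$. The count of Bowen balls follows Ledrappier–Young [LY85], and the scale-by-scale projection estimate is in the spirit of [HS12, BH25]. For hyperbolic measures the bound also follows from [LX06, BL26].

Under (b), §5 shows that $\nu$ is flat at every scale. Under (a), normal directions may be expanded by every trajectory and that argument fails. Instead, §6 proves local product structure by a covering argument modelled on Pesin's proof of absolute continuity. In §7 we pass from $C^1$ to $C^\infty$ by an argument related to Journé's lemma [Jou88]. Stable leaves of several independent futures are used throughout, as in [DDZ26].

**1.4.4. Conventions.** As in [BEFRH25], square brackets indicate manifolds and round brackets indicate vector spaces. We embed $Q$ in $\mathbb R^D$. For nearby $x,y$, let $[\![x-y]\!]\in\mathcal N(y)$ be the class of the orthogonal projection of $x-y$ to $T_yQ$. The dyadic cube containing $x$ with side in $[\rho,2\rho)$ is denoted $\mathcal C_\rho(x)$. Constants $C,c$ never depend on scales or on times.

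## 2. Technical preliminaries

### 2.1. The skew product

Let $\Omega=(\operatorname{supp}\mu)^{\mathbb Z}$ with the measure $\mathbb P=\mu^{\mathbb Z}$ and shift $T$. Put $F(\omega,x)=(T\omega,\omega_0x)$. We write $x_n=f^n_\omega x$ for the second coordinate of $F^n(\omega,x)$. When $\omega$ is fixed we omit it, and regard subsets of $\Omega\times Q$ as subsets of $Q$.

Let $E^s,E^c,E^u$ be the Oseledets bundles. We use the same superscripts for their intersections with $\mathcal Z$ and their images in $\mathcal N$.

**Theorem 2.1.1** ([BEFRH25]). *Suppose $\nu$ is ergodic and stationary, and $TQ$ has no negative subbundle.*

1. *The measure $\nu$ is $\Gamma$-invariant. Thus $\hat\nu=\mathbb P\times\nu$ is $F$-invariant and ergodic.*
2. *For a.e. $(\omega,x)$, the leafwise measure on the stable manifold $\mathcal W^s[\omega,x]$ is a smooth positive density on a properly embedded submanifold $\mathcal L^s[\omega,x]$. The same holds for $\mathcal L^u[\omega,x]\subset\mathcal W^u[\omega,x]$.*
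3. *The essential span $\mathcal Z(x)$ of the spaces $T_x\mathcal L^s[\omega,x]$, $\omega\in\Omega$, is invariant and has degree zero. Moreover $T_x\mathcal L^s=\mathcal Z^s$ and $T_x\mathcal L^u=\mathcal Z^u$.*
4. *The fiber entropy $h$ equals the sum of the exponents on $\mathcal Z^u$, and minus their sum on $\mathcal Z^s$.*

The first two parts are the main theorems on random dynamics of that paper (§1.1 and §4.1). The leaves there are orbits of unipotent groups, and so are closed. The last two parts are established in the course of the proof, in §4.3.

We call $\mathcal L^s$ and $\mathcal L^u$ *leaves*. Their dimensions are $k_s$ and $k_u$, their intrinsic balls are $B^s(x,r)$ and $B^u(x,r)$, and their Riemannian volume is $\operatorname{vol}$. The next result is proved in Appendix A.

**Proposition 2.1.2** (Smoothness along leaves). *Let $J$ be a $\Gamma$-equivariant measurable field of $m$-jets of $k$-dimensional submanifolds tangent to $\mathcal Z$. For a.e. $(\omega,x)$, near $x$ in $\mathcal L^s[\omega,x]$, the field $J$ agrees a.e. with a smooth map taking the value $J(x)$ at $x$. The same holds on $\mathcal L^u$. In particular this applies to $J=\mathcal Z$.*

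### 2.2. Tempered estimates

Let $\lambda>0$ be less than half the modulus of every nonzero exponent. Let $e^\Lambda$ bound the Lipschitz constants of the generators and their inverses.

There is $\alpha\in(0,1/2)$ such that, for every small $\varepsilon>0$, there is a measurable function $\ell\ge1$ with $\ell\circ F^{\pm1}\le e^\varepsilon\ell$ and the following properties.

- **(P1)** The Oseledets estimates for $E^s,E^c,E^u$ hold with constant $\ell$, rate $\lambda$ and error $\varepsilon$. For $n\in\mathbb Z$, the Jacobians of $f^n$ on $\mathcal Z^s$, $\mathcal Z^u$, $\mathcal Z$ are within a factor $\ell e^{\varepsilon|n|}$ of $e^{-hn}$, $e^{hn}$, $1$ respectively.
- **(P2)** The manifold $\mathcal W^s_{loc}[x]$ is a graph of radius $1/\ell$ and $C^2$ norm at most $\ell$. On it, $f^n$ is $\ell e^{-\lambda n}$-Lipschitz. The same holds for $\mathcal W^u_{loc}$ and $f^{-n}$.
- **(P3)** Each leaf meets the corresponding local manifold in a single disc, with the same bounds. On this disc, $\mathcal Z$ and the logarithm of the leafwise density are $\ell$-Lipschitz.
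- **(P4)** For fixed $\omega$, the bundles $E^s,E^u,E^{cs},E^{cu}$ at $x$ and at $y$ differ by at most $(\ell(x)+\ell(y))^C|x-y|^\alpha$.

Here $\alpha$ and $C$ do not depend on $\varepsilon$. Properties (P1), (P2) and (P4) are standard [BP07, LQ95]. The best constant in (P3) is finite by Theorem 2.1.1 and Proposition 2.1.2. It changes by a bounded factor under $F^{\pm1}$. It therefore grows subexponentially along a.e. orbit, and can be absorbed into $\ell$.

A *block* is a compact set of typical points on which $\ell$ is bounded and all these objects are continuous. Two points of a block that lie on one stable or unstable manifold lie on the same leaf.

### 2.3. Moving along leaves

**2.3.1. Exchanging two points.** Fix $\omega$ and let $\varphi$ be the leafwise density. For $g\ge0$ supported on pairs in a common stable leaf, or in a common unstable leaf,
$$\int d\nu(y)\int g(y,y')\frac{\varphi(y')}{\varphi(y)}\,d\!\operatorname{vol}(y')=\int d\nu(y')\int g(y,y')\,d\!\operatorname{vol}(y).$$
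Suppose the two points are within $1/2\ell$ of each other in the leaf, with $\ell$ evaluated at one of them. Then the ratio of densities can be dropped at the cost of a factor $2$. We refer to this as *exchanging* $y$ and $y'$.

**Lemma 2.3.2** (Few points of low density). *Let $*\in\{s,u\}$, and suppose $\ell\le1/4r$ on $E\subset\Omega\times Q$. Let $E'$ be the set of $y\in E$ with $\operatorname{vol}(E\cap B^*(y,r))<\tau r^{k_*}$. Then $\hat\nu(E')\le C\tau$.*

*Proof.* By exchanging,
$$r^{k_*}\hat\nu(E')\le C\int\operatorname{vol}\big(E'\cap B^*(y',r/2)\big)\,d\hat\nu(y').$$
If $B^*(y',r/2)$ contains some $y\in E'$, it lies in $B^*(y,r)$. So the integrand is at most $\tau r^{k_*}$. ∎

**2.3.3. Chains.** By Theorem 2.1.1(3) and Fubini, we can fix $\omega^1,\dots,\omega^k\in\Omega$ and a compact set $E_0\subset Q$ of positive measure with two properties.

- All $(\omega^i,y)$ with $y\in E_0$ lie in one block.
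- There are nearly constant vectors $e_i(y)\in\mathcal Z^s(\omega^i,y)$ that form a basis of $\mathcal Z(y)$.

Choose a linear map $z\colon\mathbb R^D\to\mathbb R^k$ that is injective on every $\mathcal Z(y)$, $y\in E_0$.

An *$R$-chain* is a sequence $y^0,\dots,y^k$ in $E_0$ with $y^i\in B^s(y^{i-1},R)$, the leaf being that of $\omega^i$. By (P3) and (P4), along a chain $\mathcal Z$ varies by $O(R)$ and each $\mathcal Z^s(\omega^i,\cdot)$ varies by $O(R^\alpha)$. Hence
$$y^k=y^0+v_1+\dots+v_k+O(R^{1+\alpha}),\tag{2.1}$$
where $v_i$ is the projection of the $i$-th step to $\mathcal Z^s(\omega^i,y^0)$. If the steps are weighted by normalized leaf volume, then $\sum v_i$ has density $O(R^{-k})$ on $\mathcal Z(y^0)$. The same is true for chains read backwards.

Let $E\subset E_0$. The Lebesgue density theorem and Egorov's theorem give sets $E=E^0\supset E^1\supset\dots\supset E^j$, each of almost the measure of $E$, such that
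$$\operatorname{vol}\big(B^s(y,R)\setminus E^{i}\big)=o(R^{k_s})\tag{2.2}$$
uniformly for $y\in E^{i+1}$ and for each of the $k$ families of leaves.

**Lemma 2.3.4** (Upper density). *For a.e. $x$ we have $\sup_r\nu(B(x,r))/r^k<\infty$.*

*Proof.* Slice the leaves of $\omega^i$ into curves nearly parallel to $e_i$. This writes $z_*(\nu|_{E_0})$ as an integral of absolutely continuous measures on curves in $k$ ways, with directions in $k$ independent cones. A measure on $\mathbb R^k$ with this property is absolutely continuous, by the theorem of De Philippis and Rindler [DR16] (see [DMR17] for this formulation).

Lebesgue differentiation gives $\nu(E_0\cap B(x,r))=O(r^k)$ for a.e. $x\in E_0$. The Besicovitch density theorem allows us to remove $E_0$ from this bound. The conclusion is $\Gamma$-invariant, so it holds a.e. ∎

The supremum changes by a bounded factor under each generator. So we may add one more property of $\ell$.

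- **(P5)** $\nu(B(x,r))\le\ell r^k$ for all $r$.

### 2.4. Non-concentration

Under either (a) or (b), no nonzero invariant subbundle of $\mathcal N$ has all exponents $\le0$. Indeed, under (a) its preimage in $TQ$ would be negative.

**Lemma 2.4.1.** *There are $s>0$ and sets $\mathcal R_\theta\subset\Omega\times Q$, defined for small $\theta$, with the following properties.*

1. *For a.e. $x$ and every nonzero $\xi\in\mathcal N(x)$,*
$$\mathbb P\{\omega:(\omega,x)\in\mathcal R_\theta,\ \angle(\xi,\mathcal N^{cs}(\omega,x))\le\theta\}\le\theta^s .$$
2. *For $\kappa>0$ and a.e. $\hat x=(\omega,x)$ there is $\theta(\hat x)>0$ such that $F^{-n}\hat x\in\mathcal R_\theta$ whenever $n\ge0$ and $\theta\le\theta(\hat x)e^{-\kappa n}$.*

*Under (b), the time-reversed statement, with $\mathcal N^{cu}$, also holds.*

*Proof.* The vectors that lie in $\mathcal N^{cs}(\omega,x)$ for a.e. $\omega$ form an invariant subbundle with all exponents $\le0$. This subbundle therefore vanishes. By compactness of the unit sphere, there are $p,\theta_0>0$ and a set $X_0$ with $\nu(X_0)\ge1/2$ such that
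$$\mathbb P\{\angle(\xi,\mathcal N^{cs})>3\theta_0\}\ge p$$
for all $x\in X_0$ and all $\xi$.

Choose $L$ and a subspace $V(\omega,x)$, depending only on $x,\omega_0,\dots,\omega_{L-1}$, that is $\theta_0$-close to $\mathcal N^{cs}$ outside a set $B$ with $\hat\nu(B)<p/10$. Put
$$\psi(\omega,x)=p1_{X_0}(x)-\mathbb P(B\,|\,x)-1_B(\omega,x).$$
Then $\int\psi>0$. Let $J=\lfloor\log(1/\theta)/4\Lambda\rfloor$, and let $\mathcal R_\theta$ be the set where $\sum_{j<J}\psi\circ F^j\ge\frac J2\int\psi$. Part 2 follows from the Birkhoff theorem.

For part 1, let $I_j$ be the indicator of the event that $Df^j\xi$ makes an angle greater than $2\theta_0$ with $V\circ F^j$. Its expectation given $\omega_0,\dots,\omega_{j-1}$ is at least $p1_{X_0}(x_j)-\mathbb P(B\,|\,x_j)$.

On the event in part 1, $Df^j\xi$ stays within angle $\theta e^{2\Lambda J}\le\theta_0$ of $\mathcal N^{cs}$ for $j<J$. Hence $I_j\le1_B\circ F^j$. The sum of the $I_j$ then falls short of the sum of their conditional expectations by at least $\frac J2\int\psi$. The difference is a sum of $L$ martingales with bounded increments, so Azuma's inequality gives part 1.

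Since $\nu$ is $\Gamma$-invariant, the same proof applies to the inverse walk under (b). ∎

We take blocks small enough that $\theta(\hat x)$ is bounded below on them.

## 3. Main theorems and proofs

### 3.1. The technical statements

In the next three propositions we assume the hypotheses of Theorem 1.1.2.

**Proposition 3.1.1** (Dimension). *For every $\sigma>0$,*
$$\nu\{x:\nu(\mathcal C_\rho(x))\le\rho^{k+\sigma}\}\to0\quad\text{as }\rho\to0 .$$

**Proposition 3.1.2** (A $C^1$ sheet). *There is a set of positive measure contained in a $C^1$ submanifold of dimension $k$, which is tangent to $\mathcal Z$ on that set.*

**Proposition 3.1.3** (A smooth sheet). *The submanifold in Proposition 3.1.2 can be taken to be $C^\infty$.*

These are proved in §4, in §§5–6, and in §7 respectively.

### 3.2. Proof of the main theorems assuming §3.1

*Proof of Theorem 1.1.2.* By ergodicity, the $\Gamma$-translates of the smooth sheet carry $\nu$. Cover them, up to a null set, by embedded discs $M_1,M_2,\dots$ whose boundaries have measure zero. Then
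$$M=\bigsqcup_i\Big(M_i\setminus\bigcup_{j<i}\overline{M_j}\Big)$$
is injectively immersed and has full measure. By Lemma 2.3.4, $\nu$ is absolutely continuous with respect to its volume. ∎

*Proof of Theorem 1.3.1.* Let $V$ be a subquotient. Since $\nu$ is invariant, $f\mapsto\int\log\operatorname{Jac}(Df|_V)\,d\nu$ is a homomorphism on $\Gamma$. As $\mu$ is symmetric, $V$ has degree zero. So there is no negative subbundle, and (b) holds. ∎

*Proof of Theorem 1.3.2.* Take a finitely supported symmetric $\mu$ that generates a dense subgroup $\Gamma$. The stabilizer of a measurable set or subbundle is closed. Hence $\nu$ is $\Gamma$-ergodic, and $\Gamma$-invariant subquotients are $\mathrm{SL}(2,\mathbb R)$-invariant.

By the Cartan decomposition and Furstenberg's theorem, the top $\mu$-exponent of a subquotient is a positive multiple of its top exponent for the diagonal flow. The exponents of the flow are symmetric about zero. So Theorem 1.3.1 applies. ∎

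*Proof of Theorem 1.2.1.* Let $V$ be an invariant subbundle with radical $I=V\cap V^\varpi$. The quotient $V/I$ is symplectic, so $\deg V=\deg I$. By uniform expansion this is positive unless $I=0$. Hence there is no negative subbundle, and $\mathcal Z$, which has degree zero, is symplectic.

If there is no zero exponent, (a) holds. Suppose $\mu$ is symmetric. Every nonzero invariant subbundle of $\mathcal N\cong\mathcal Z^\varpi$ has a positive exponent, because lines are isotropic. It has degree zero, as in the proof of Theorem 1.3.1. So (b) holds.

Apply Theorem 1.1.2, and shrink $M$ to the open set where $\varpi|_M$ is nondegenerate. The density of $\nu$ with respect to the symplectic volume is $\Gamma$-invariant $\nu$-a.e. By ergodicity it is constant $\nu$-a.e. ∎

## 4. The dimension bound

We prove Proposition 3.1.1 by showing that extra dimension would produce extra entropy.

### 4.1. Choice of scales

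Suppose that the set in the proposition has measure at least $\delta$ for arbitrarily small $\rho$. Fix $\eta<\alpha$, small enough for (4.2) below. For an integer $I$ chosen later, define
$$\rho_I=\rho,\qquad \rho_{i+1}=\rho_i^{1+\eta},\qquad w_i=\rho_{i+1}/\rho_i,\qquad \mathcal C_i=\mathcal C_{\rho_i}\qquad(0\le i<I).$$
A cube of level $i+1$ is *light* if its mass is at most $w_i^{k+\sigma/2}$ times that of its parent.

Outside a set of measure $o(1)$ we have $\nu(\mathcal C_i(x))\ge\rho_i^{D+1}$ for all $i$. So there is $m$, depending only on $\sigma,\eta,D$, and an index $i_*\ge I-m$ such that the light cubes of level $i_*+1$ have total mass at least $\delta/2m$. Call their union $H$.

Fix a block $\mathcal G$ of measure at least $1-\delta/20m$. Fix a subset $\mathcal G_1$ of measure at least $1-\delta/10m$ such that $\mathcal G$ fills half of every small ball $B^u(y,r)$ with $y\in\mathcal G_1$. For a large constant $A$, define the slab
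$$\Sigma_i(x)=\{y\in\mathcal C_i(x):\operatorname{dist}(y-x,E^{cs}(x))\le A\rho_{i+1}\}.$$

### 4.2. The mass of a slab

For $x\in\mathcal G$, the unstable leaves of nearby points of $\mathcal G$ are uniformly transverse to $E^{cs}(x)$. Each therefore meets the slab in volume $O(\rho_{i+1}^{k_u})$. Exchanging along balls of radius $\rho_i$ gives
$$\nu(\mathcal G\cap\Sigma_i(x))\le Cw_i^{k_u}\,\nu(B(x,C\rho_i)).\tag{4.1}$$

**Lemma 4.2.1** (Gain at one scale). *There is $c_1>0$, depending only on $\sigma,D,s$, with the following property. For $i=i_*$, and all $(\omega,x)\in\mathcal G_1$ with $x\in H$ outside a set of measure $o(1)$,*
$$\nu(\mathcal G_1\cap H\cap\Sigma_i(x))\le w_i^{k_u+c_1}\nu(\mathcal C_i(x)).$$

*Proof.* Put $w=w_i$ and $\tau=\min(1/2,\sigma/4D)$. Consider the triples $(\omega,x,y)$ with $x,y\in\mathcal G_1\cap H$ and $y\in\Sigma_i(x)$. Give them the measure $\nu(\mathcal C_i(x))^{-1}d\mathbb P\,d\nu\,d\nu$. By (P4), $x-y$ is within $C\rho_iw$ of $E^{cs}(y)$.

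*First case: $\operatorname{dist}(x-y,\mathcal Z(y))\le\rho_iw^{1-\tau}$.* Then $x-y$ is within $C\rho_iw^{1-\tau}$ of $\mathcal Z^{cs}(y)$, which has dimension $k-k_u$. Given $y$, this confines $x$ to $Cw^{-(k-k_u)-D\tau}$ light cubes. These triples have mass at most $Cw^{k_u+\sigma/4}$.

*Second case: the remaining triples.* Choose $y'\in\mathcal G\cap B^u(y,\rho_i)$ according to volume, and exchange $y$ and $y'$. By (P3), the vector $\xi=[\![x-y']\!]$ has norm at least $c\rho_iw^{1-\tau}$. By (P4), it lies within $C\rho_iw$ of $\mathcal N^{cs}(y')$.

The vector $\xi$ does not depend on $\omega$. So for given $x,y'$, Lemma 2.4.1 shows that this event has probability at most $Cw^{\tau s}$. Given $\omega,x,y'$, the possible points $y$ fill a fraction $O(w^{k_u})$ of $B^u(y',\rho_i)$. These triples have mass at most $Cw^{k_u+\tau s}$.

The lemma now follows from Markov's inequality. ∎

### 4.3. Counting Bowen balls

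The return time to $\mathcal G$ is integrable. Mañé's construction (see [LY85, §2.4] and [LQ95]) therefore gives a partition $\mathcal P$ of finite entropy with the following property. If $x\in\mathcal G$ and $y$ lie in the same atom of $\bigvee_{j=0}^nF^{-j}\mathcal P$, then $y_j$ stays in the Lyapunov chart at $x_j$ for $0\le j\le n$.

Take $n=\lceil M\log(1/\rho)\rceil$, with $M$ large in terms of $\lambda$ and $\Lambda$. For such $x,y$ with $|x-y|\ge\rho$ we have
$$\operatorname{dist}(y-x,E^{cs}(x))\le C|x-y|^{1+\eta}.\tag{4.2}$$
Otherwise, if $\eta<\lambda/8\Lambda$, the displacement enters the unstable cone within $\log(1/|x-y|)/4\Lambda$ steps, during which the dynamics is essentially linear. It then leaves the chart before time $n$.

Let $G$ be the set of points of $\mathcal G_1$ lying over $H$ that satisfy Lemma 4.2.1 and the following conditions:

- for each $i$, $\nu(B(x,C\rho_i))\le\rho^{-\varepsilon}\nu(\mathcal C_i(x))$;
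- for each $i$, $\nu(\mathcal G_1\cap\mathcal C_i(x))\ge\rho^\varepsilon\nu(\mathcal C_i(x))$;
- the atom of $x$ has $\nu$-measure at least $e^{-(h+\varepsilon)n}$.

The first two conditions fail on sets of measure $O(\rho^\varepsilon)$. The third fails on a set of measure $o(1)$, by the Shannon–McMillan–Breiman theorem. So $\hat\nu(G)\ge\delta/4m$.

Fix $\omega$, and let $S$ be the intersection of $G$ with one atom. Suppose a cube of level $i$ contains $x\in S$. By (4.2), its subcubes that meet $S$ lie in $\Sigma_i(x)$. By (4.1), they carry a fraction at most $C\rho^{-2\varepsilon}w_i^{k_u}$ of its mass. For $i=i_*$, Lemma 4.2.1 improves this by a factor $w_{i_*}^{c_1}$.

Now consider a cube of level $I$. The part of $S$ on a small unstable disc is mapped by $f^n$ into a single local leaf. By (P1) it has volume at most $Ce^{-(h-\varepsilon)n}$. Exchanging along balls of radius $\rho$ shows that $S$ carries a fraction at most $C\rho^{-k_u-\varepsilon}e^{-(h-\varepsilon)n}$ of the mass of the cube.

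Multiplying these bounds,
$$\nu(S)\le C\rho^{-(2I+1)\varepsilon}\,\rho_0^{-k_u}\,w_{i_*}^{c_1}\,e^{-(h-\varepsilon)n}.$$
Since $i_*\ge I-m$, we have $w_{i_*}^{c_1}\le\rho^{c_2}$, with $c_2>0$ independent of $I$ and $\varepsilon$. Choose $I$ so that $\rho_0^{-k_u}\le\rho^{-c_2/4}$, and then choose $\varepsilon$ small. At most $e^{(h+\varepsilon)n}$ atoms meet $G$, so $\hat\nu(G)\le\rho^{c_2/2}$. This contradiction proves Proposition 3.1.1. ∎

## 5. Flatness

In this section we assume (b) and prove Proposition 3.1.2.

### 5.1. Transverse pairs are rare

**Lemma 5.1.1.** *There are $\beta>0$ and a set $E_1\subset Q$ of positive measure such that, for small $\rho$,*
$$\nu\times\nu\{(x,y):y\in E_1,\ |x-y|\le\rho,\ \operatorname{dist}(x-y,\mathcal Z(y))\ge\rho^{1+\beta}\}\le\rho^{k+\beta s}.$$

*Proof.* Put
$$\eta=\alpha/20\Lambda,\qquad \beta=\lambda\eta/10,\qquad J=\lfloor\eta\log(1/\rho)\rfloor,\qquad R=\rho^{1-\alpha/10}.$$
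For $|j|\le2J$, we may replace $f^j$ by its derivative on balls of radius $CR$ with error $o(\rho)$. Also $R^{1+\alpha}e^{\Lambda|j|}=o(\rho)$.

Take a block $\mathcal G$ of large measure. By (2.2), there is a set $\mathcal E\subset\Omega\times E_0$ of positive measure from whose points at least half of all $R$-chains end in $\mathcal G$, for all small $R$. By the ergodic theorem, most points of $\mathcal G$ visit $\mathcal E$ during every interval $[J,2J]$ with $J\ge J_0$. Let $E_1$ be the set of $y$ such that $(\omega,y)$ is such a point with probability at least $1/2$.

Let $(x,y)$ be a pair in the lemma. By Lemma 2.4.1, with probability at least $1/4$ the following all hold:

- $(\omega,y)\in\mathcal G$;
- $[\![x-y]\!]$ makes an angle at least $\rho^\beta$ with $\mathcal N^{cs}$;
- $F^j(\omega,y)\in\mathcal E$ for some $j\in[J,2J]$.

At that time, $|[\![x_j-y_j]\!]|\ge c\rho^{1+2\beta}e^{\lambda J}\ge\rho^{1-7\beta}$. The measure $\mathbb P\times\nu\times\nu$ is invariant, so we may shift time by $j$. It then suffices to bound, for each $j$, the measure of the triples with
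$$(\omega,y)\in\mathcal E,\qquad|x-y|\le R,\qquad|x_{-j}-y_{-j}|\le\rho,\qquad|[\![x-y]\!]|\ge\rho^{1-7\beta}.$$

Attach to $y$ a random $R$-chain ending at a point $y'\in\mathcal G$. Exchange $k$ times, so that $y'$ becomes the variable distributed by $\nu$. By (2.1), the vector $\xi=[\![x-y']\!]$ satisfies
$$|\xi|\ge\tfrac12\rho^{1-7\beta},\qquad |Df^{-j}\xi|\le3\rho .$$
By (P1), $\xi$ makes an angle at most $\rho^{6\beta}$ with $\mathcal N^{cu}(\omega,y')$. Three factors now bound the measure.

- Given $y'$, the point $x$ lies in a ball of mass $O(R^k)$, by (P5).
- Given $x$ and $y'$, the angle condition has probability at most $\rho^{6\beta s}$, by the time-reversed Lemma 2.4.1.
- Given $\omega,x,y'$, write $y=y'+v+O(R^{1+\alpha})$, where $v\in\mathcal Z(y')$ has density $O(R^{-k})$. The vector $Df^{-j}v$ must lie in a prescribed ball of radius $3\rho$. By (P1) this has probability $O(\rho^ke^{\varepsilon j}R^{-k})$.

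The product is $O(\rho^{k+6\beta s}e^{2\varepsilon J})$. Take $\varepsilon$ small and sum over $j$. ∎

### 5.2. The Whitney condition

By Markov's inequality and the Borel–Cantelli lemma, after decreasing $\beta$ there are $s_1>0$ and a compact set $E_2$ of positive measure, on which $\mathcal Z$ is continuous, such that
$$\nu\{x\in B(y,\rho):\operatorname{dist}(x-y,\mathcal Z(y))\ge\rho^{1+\beta}\}\le\rho^{k+s_1}\tag{5.1}$$
for all $y\in E_2$ and all small $\rho$.

Choose $\eta<\beta$ and $\sigma>0$ with $(k+2\sigma)(1+\eta)^2<k+s_1$. For small $\rho_0$ and $\delta$, put
$$\rho_{i+1}=\rho_i^{1+\eta},\qquad a_i=\rho_0^\sigma\rho_i^k\prod_{j<i}\delta2^{-j}.$$
For fixed $\delta$ and small $\rho_0$ we have $a_i\ge\rho_i^{k+2\sigma}$.

Let $\mathcal C$ be a cube of side about $\rho_i$ that meets $E_2$ and has mass at least $a_i$. By (5.1), all but $C\rho_i^{k+s_1}$ of its mass lies in $C(\rho_i/\rho_{i+1})^k$ cubes of the next level. So its subcubes of mass less than $a_{i+1}$ carry at most
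$$C(\delta2^{-i}+\rho_i^{s_1-2\sigma})\,\nu(\mathcal C).$$
These losses are summable. By Proposition 3.1.1, most points have $\nu(\mathcal C_{\rho_0}(x))\ge a_0$. Hence there is a compact set $E_3\subset E_2$ of positive measure with $\nu(\mathcal C_{\rho_i}(x))\ge\rho_i^{k+2\sigma}$ for all $x\in E_3$ and all $i$.

Let $x,y\in E_3$ be at a small distance $\rho$. The ball $B(x,C\rho^{1+\eta})$ has mass at least $\rho^{(k+2\sigma)(1+\eta)^2}$. This exceeds the bound (5.1) for $B(y,2\rho)$. Therefore
$$\operatorname{dist}(x-y,\mathcal Z(y))\le C|x-y|^{1+\eta}.$$
By Whitney's extension theorem, $E_3$ lies locally on a $C^1$ submanifold tangent to $\mathcal Z$. ∎

## 6. Local product structure

In this section we assume (a) and prove Proposition 3.1.2. We show that, with positive probability, the stable leaf of one point meets the unstable leaf of another.

### 6.1. Setup

Put $\kappa=\lambda/4$ and $\beta=\alpha\min(1,s)/20$, and take $\varepsilon$ much smaller than $\beta$. Let $G$ be a block of positive measure. We take its projection to $Q$ so small that the local stable and unstable manifolds of any two of its points, for the same $\omega$, meet in exactly one point.

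For small $R$, put
$$\rho=R^{1+\alpha},\qquad r_n=Re^{-\kappa n},\qquad\theta_n=r_n^{\alpha/2}.$$
When $n$ is fixed we write $r=r_n$. We write $A\preceq B$ for $A\le r^{-C\varepsilon}B$, with $C$ independent of $\varepsilon$, $n$ and $R$. Thus $\ell\preceq1$ on $F^{-n}G$.

Define the following sets.

- $\Lambda_n$ is the subset of $\mathcal R_{\theta_n}$ where $\ell\le r^{-2\varepsilon/\kappa}$. It contains $F^{-n}G$ when $R$ is small.
- $\Lambda_n'$ consists of the $y\in F^{-n}G$ with $\operatorname{vol}(\Lambda_n\cap B^u(y,r))\ge r^{k_u+\beta}$.
- $\Lambda_n''$ consists of the $y\in\Lambda'_n$ with $\operatorname{vol}(\Lambda_n'\cap B^s(y,r))\ge r^{k_s+\beta}$.

Put $G_R=\bigcap_nF^n\Lambda_n''$. By Lemma 2.3.2, $\hat\nu(G\setminus G_R)\le C\sum r_n^\beta$, which tends to $0$ with $R$.

Fix a small constant $\delta$. Let $G_R^*$ be the set of $y\in G_R$ with
$$\operatorname{vol}(B^s(y,2R)\setminus G_R)\le\delta R^{k_s}.$$
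By Lebesgue density and exchanging, $\hat\nu(G\setminus G_R^*)\to0$.

An *initial pair* is a triple $(\omega,x,y)$ with $x,y\in G_R^*$ and $|x-y|\le\rho$. By Proposition 3.1.1 and Cauchy–Schwarz,
$$\text{the initial pairs have measure at least }\rho^{k+\varepsilon}.\tag{6.1}$$
By (P2) and (P4), the stable manifolds of an initial pair stay within $C\rho$ of each other on balls of radius $CR$.

**Definition 6.1.1.** Fix an initial pair. Let $x'\in G_R\cap B^s(x,R/2)$ and $y'\in G_R\cap B^s(y,2R)$.

- We call $y'$ an *$n$-partner* of $x'$ if $|x'_{-j}-y'_{-j}|\le r_j$ for $0\le j\le n$.
- The two points are *aligned at time $n$* if the planes $\mathcal Z^s(x'_{-n})$ and $\mathcal Z^s(y'_{-n})$ are $r^\beta$-close, and $x'_{-n}-y'_{-n}$ is within $r^{1+\beta}$ of $\mathcal Z^s(y'_{-n})$.
- $\mathrm{Fail}_n(x,y)$ is the set of $x'$ having an $n$-partner that is not aligned with it at time $n$.

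Let $y'$ be an $n$-partner of $x'$, and let $q=\mathcal W^u_{loc}[y']\cap\mathcal W^s_{loc}[x']$. Then
$$|q_{-j}-y'_{-j}|\le C\rho e^{-\lambda j}\le Cr_j^{1+\alpha},\qquad q_{-j}\in\mathcal W^s_{loc}[x'_{-j}]\qquad(0\le j\le n).\tag{6.2}$$
The second assertion follows by induction on $j$, since $q_{-j}$ stays within $2r_j$ of $x'_{-j}$.

### 6.2. Failure is rare

**Proposition 6.2.1.** *The integral of $\operatorname{vol}(\mathrm{Fail}_n(x,y))$ over all initial pairs is at most $R^{k_s}\rho^kr_n^{\alpha s/4}$.*

*Proof.* Call $(\omega,a,b)$ a *witness* if $a,b\in G$, $b_{-n}\in\Lambda_n'$, and the following hold.

- **(W1)** $|a_{-j}-b_{-j}|\le Ce^{\varepsilon j}r_j$ for $0\le j\le n$.
- **(W2)** $b$ is within $C\rho$ of $\mathcal W^s_{loc}[a]$.
- **(W3)** The vector $v=a_{-n}-b_{-n}$ satisfies $\operatorname{dist}(v,E^s(b_{-n}))\preceq r^{1+\alpha}$ and $\operatorname{dist}(v,\mathcal Z(b_{-n}))\ge r^{1+5\beta}$.

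Let $W$ be the measure of the set of witnesses. Put $V=r^{k_s}e^{-hn}$. Up to $\preceq$, this is the volume of the image under $f^n$ of a stable ball of radius $r$ centered in $F^{-n}G$.

*Step 1: witnesses are rare.* Work at time $-n$. Choose $b'\in\Lambda_n\cap B^u(b_{-n},r)$ according to volume, and exchange $b_{-n}$ and $b'$. This costs a factor $Cr^{-k_u-\beta}$.

By (P3), (P4) and (W3), the vector $[\![a_{-n}-b']\!]$ makes an angle at most $\theta_n$ with $\mathcal N^s(b')$. Given $a_{-n}$ and $b'$, this has probability at most $\theta_n^s$. Given $b'$, the mass of the possible $a_{-n}$ is $\preceq r^k$, by (P5).

Given $\omega$, $a$ and $b'$, take two possible points $b$. By (W1) they stay on a common local unstable leaf from time $-n$ to time $0$. By (W2) they end within $C\rho$ of each other. So the possible $b_{-n}$ have volume $\preceq\rho^{k_u}e^{-hn}$. Altogether,
$$W\preceq V\rho^{k_u}r^{\alpha s/2-\beta}.\tag{6.3}$$

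*Step 2: a failure produces many witnesses.* Let $x'\in\mathrm{Fail}_n(x,y)$, with a non-aligned partner $y'$. Take
$$a_{-n}\in\Lambda_n'\cap B^s(x'_{-n},r),\qquad b_{-n}\in\Lambda'_n\cap B^s(y'_{-n},r).$$
Each of these two sets has volume at least $r^{k_s+\beta}$. Conditions (W1) and (W2) hold by (P2). The first part of (W3) follows from (6.2) and (P4).

Up to an error $\preceq r^2$, the class of $a_{-n}-y'_{-n}$ modulo $\mathcal Z^s(y'_{-n})$ is an affine function on a ball of radius $r$. By non-alignment its supremum is at least $cr^{1+\beta}$. So its norm exceeds $r^{1+4\beta}$ outside a fraction $O(r^{3\beta})$ of the ball.

We have $\mathcal Z=\mathcal Z^s\oplus\mathcal Z^u$, and $v$ is nearly in $E^s$. Hence the second part of (W3) holds for at least half of the choices of $a$ and for all choices of $b$.

At time $0$, these witnesses have product volume $\succeq r^{2\beta}V^2$. A given witness arises from a set of points $x'$ of volume $\preceq V$. Let $w(x,y)$ be the product volume of the witnesses in $B^s(x,CR)\times B^s(y,CR)$. By Fubini,
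$$\operatorname{vol}(\mathrm{Fail}_n(x,y))\preceq r^{-2\beta}V^{-1}w(x,y).\tag{6.4}$$

*Step 3.* Integrate $w$ over the initial pairs, exchanging $x$ with $a$ and $y$ with $b$. For given $a,b$, the pairs $(x,y)$ with $|x-y|\le\rho$ have product volume $O(R^{k_s}\rho^{k_s})$. So the integral is $O(R^{k_s}\rho^{k_s}W)$.

By (6.3), (6.4) and $k=k_s+k_u$, the integral in the proposition is $\preceq R^{k_s}\rho^kr^{\alpha s/2-3\beta}$. This suffices. ∎

Sum over $n$ and compare with (6.1). For small $R$, a positive measure set of initial pairs satisfies
$$\operatorname{vol}\Big(\bigcup_n\mathrm{Fail}_n(x,y)\Big)\le\delta R^{k_s}.$$
We call these pairs *good*.

### 6.3. Matching two leaves

**Proposition 6.3.1.** *Let $(x,y)$ be a good pair. Let $B\subset G_R\cap B^s(y,2R)$ be compact, with $\operatorname{vol}(B^s(y,2R)\setminus B)\le2\delta R^{k_s}$. If $\delta$ is small, then $\mathcal W^u_{loc}[x']$ meets $B$ for a set of $x'\in G\cap B^s(x,R/2)$ of positive volume.*

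*Proof.* Let $\mathcal L_x$ and $\mathcal L_y$ be the local stable leaves of $x$ and $y$. Put
$$\mathcal D_n(x',t)=\{p\in Q:|p_{-j}-x'_{-j}|\le tr_j\text{ for }0\le j\le n\},\qquad t_0=e^{-\Lambda-\kappa}.$$
Then $\mathcal D_n(x',t_0)\subset\mathcal D_{n+1}(x',1)$.

*Claim.* If $x'$ never fails and has an $n$-partner $y'$, then
$$\operatorname{vol}(\mathcal L_x\cap\mathcal D_n(x',2t_0))\le C\operatorname{vol}(\mathcal L_y\cap\mathcal D_n(x',t_0)).\tag{6.5}$$

To prove this, write the leaves of $x'_{-n}$ and $y'_{-n}$ as graphs $\phi$ and $\phi'$ over $\mathcal Z^s(x'_{-n})$. By alignment, $|\phi(v)-\phi'(v)|\preceq r^{1+\beta}$ for $|v|\le3r$. Define a norm on $\mathcal Z^s(x'_{-n})$ by
$$N(v)=\max_{0\le j\le n}|Df^{n-j}v|/r_j .$$
For $\psi=\phi$ and for $\psi=\phi'$ we have, uniformly as $R\to0$,
$$\max_{0\le j\le n}|f^{n-j}\psi(v)-x'_{-j}|/r_j=N(v)+o(1).$$
To see this, split the range of $j$ at $n-j=C\varepsilon\log(1/r)$. For smaller $n-j$, use Taylor's formula and $\varepsilon\ll\beta$. For larger $n-j$, the terms on both sides are $o(1)$, by contraction along stable manifolds and (6.2).

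A point of $\mathcal L_x\cap\mathcal D_n(x',2t_0)$ stays on the local leaf of $x'_{-j}$ for $j\le n$. So this set is contained in $f^n\phi(\{N\le3t_0\})$. On the other hand, $\mathcal L_y\cap\mathcal D_n(x',t_0)$ contains $f^n\phi'(\{N\le t_0/2\})$.

The point $y'$ is a $j$-partner for every $j\le n$, so it is aligned with $x'$ at all of these times. The two Jacobians of $f^n$ therefore differ by a factor at most $\exp(C\sum r_j^{\beta/2})$. This proves (6.5).

Now let $X$ be the set of $x'\in G_R\cap B^s(x,R/2)$ that never fail and whose local unstable manifold misses $B$. Every $x'\in X$ has a $0$-partner in $B$. If it had an $n$-partner in $B$ for every $n$, compactness would give a point of $B$ on $\mathcal W^u_{loc}[x']$. So there is a last such $n=n(x')$. Then $\mathcal D_{n(x')}(x',t_0)$ misses $B$.

Select a maximal disjoint family of these sets, in order of increasing $n(x')$. By the triangle inequality, the corresponding sets $\mathcal D_{n(x')}(x',2t_0)$ cover $X$. By (6.5),
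$$\operatorname{vol}(X)\le C\operatorname{vol}(B^s(y,2R)\setminus B)\le2C\delta R^{k_s}.$$
The points of $B^s(x,R/2)$ that fail or lie outside $G_R$ have volume at most $2\delta R^{k_s}$. For small $\delta$, a set of positive volume remains. ∎

### 6.4. Tangent planes

Fix $\omega$ for which the good pairs have positive $\nu\times\nu$ measure. Let $\mathcal U$ and $\mathcal S$ be the families of local unstable and stable manifolds through $G$. Let $m_{\mathcal U}$ and $m_{\mathcal S}$ be the images of $\nu|_G$ on them. Write $[\mathsf u,\mathsf s]$ for the intersection point of $\mathsf u\in\mathcal U$ and $\mathsf s\in\mathcal S$. Let $m$ be the image of $m_{\mathcal U}\times m_{\mathcal S}$ under this injective map.

The measures $m$ and $\nu|_G$ are not mutually singular. Otherwise there is a $\nu$-null set $Y$ with $m(G\setminus Y)=0$. For a.e. $y$, the set $Y$ is null in the stable leaf of $y$, so in Proposition 6.3.1 we may take $B$ disjoint from $Y$. For a.e. $y$, the set of $x'\in G$ whose unstable manifold meets that of $y$'s stable manifold in $G\setminus Y$ is $\nu$-null. It is therefore null in the stable leaf of a.e. $x$. This contradicts the proposition.

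So there is a set $E\subset G$ of positive measure on which $m$ and $\nu$ are equivalent. Their conditional measures on $E$ are then equivalent as well. Take a typical point $p=[\mathsf u_0,\mathsf s_0]\in E$. By the Besicovitch and Lebesgue differentiation theorems:

- the image of $m_{\mathcal U}$ under $\mathsf u\mapsto[\mathsf u,\mathsf s_0]$, magnified at $p$ by $1/t$ and divided by $t^{k_s}$, converges as $t\to0$ to a positive multiple of Lebesgue measure on $\mathcal Z^s(p)$;
- the analogous statement holds for $m_{\mathcal S}$ and $\mathcal Z^u(p)$.

The tangent planes of the local manifolds are continuous. Hence
$$[\mathsf u,\mathsf s]-p=([\mathsf u,\mathsf s_0]-p)+([\mathsf u_0,\mathsf s]-p)+o(|[\mathsf u,\mathsf s]-p|).$$
So the magnifications of $m|_E$ at $p$, divided by $t^k$, converge to a positive multiple of Lebesgue measure on $\mathcal Z(p)$.

A Radon measure with this property at a.e. point is carried by countably many $C^1$ submanifolds tangent to the limit planes [Sim83, Theorem 11.8]. This proves Proposition 3.1.2 under (a). ∎

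## 7. Higher regularity

We prove Proposition 3.1.3. The case $k=0$ is trivial. We use the following criterion.

**Theorem 7.1.1** (Liu–Tai [LT94]). *Let $g$ be measurable on a subset of $\mathbb R^k$. Suppose that at a.e. point $z$ there is a polynomial $p_z$ of degree at most $m$ with*
$$\operatorname*{ap\,limsup}_{z'\to z}\frac{|g(z')-p_z(z')|}{|z'-z|^{m+1}}<\infty .$$
*Then $g$ agrees with a $C^{m+1}$ function outside a set of arbitrarily small measure.*

Suppose $\nu$ is carried by countably many $C^m$ submanifolds of dimension $k$, tangent to $\mathcal Z$. For $m=1$ this follows from Proposition 3.1.2 and ergodicity. We prove the same statement for $m+1$.

By Lemma 2.3.4, $\nu$ is absolutely continuous on these submanifolds. Two of them have the same $m$-jet at a.e. point of their intersection. So their jets define an equivariant field $J$, which is smooth along leaves by Proposition 2.1.2.

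Choose a compact set $E\subset E_0$ of positive measure with the following properties:

- $E$ lies on the graph of a $C^m$ function $g$ of the coordinate $z$;
- on $E$, the measure $\nu$ is equivalent to the volume of this graph;
- $J$ has uniform $C^1$ bounds along the $k$ families of leaves through $E$, on balls of uniform radius.

Let $p_y$ be the polynomial of degree $m$ in $z$ determined by $J(y)$.

Along a leaf, the derivative of the $j$-jet for $j<m$ is the one prescribed by the $(j+1)$-jet. This holds at each density point of the intersection of the leaf with one of the $C^m$ submanifolds, and so everywhere by continuity. Consequently the derivative of $y\mapsto p_y(z')$ along the leaf is $O(|z'-z(y)|^m)$. If $y,y'$ are consecutive points of a $\rho$-chain in $E$, it follows that
$$|p_y(z')-p_{y'}(z')|=O(\rho^{m+1})\qquad\text{for }|z'-z(y)|=O(\rho).\tag{7.1}$$

Put $\delta_j=\rho^{1+j\alpha/2}$ for $0\le j\le j_0$, where $j_0$ is chosen so that $\delta_{j_0}\le\rho^{m+1}$. Let $x$ belong to the set $E^{k(j_0+1)}$ of (2.2). Choose independent random vectors $v_{ij}$, uniform in the $\delta_j$-ball of $\mathcal Z^s(\omega^i,x)$, and set
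$$z'=z(x)+\sum_{i,j}z(v_{ij}).$$
The density of $z'$ is at least $c\rho^{-k}$ on the ball $B(z(x),c\rho)$.

Starting at $x$, follow $j_0+1$ successive chains. In the $j$-th chain, the $i$-th step is the one whose projection to $\mathcal Z^s(\omega^i,x)$ is $v_{ij}$ plus a correction. The corrections are chosen to cancel, to first order, the error in the $z$-coordinate left by the previous chain.

All of these points are joined to $x$ by $O(1)$ steps of length $O(\rho)$. So the $j$-th chain leaves an error $O(\delta_j\rho^\alpha)=o(\delta_{j+1})$. Given the earlier steps, each step therefore has bounded density in a leaf ball of radius $O(\delta_j)$. By (2.2), with probability $1-o(1)$ all the points lie in $E$.

In that event the endpoint $y$ satisfies $|z(y)-z'|\le\rho^{m+1}$ and $p_y(z(y))=g(z(y))$. By (7.1), and since $g$ and $p_x$ are Lipschitz,
$$|g(z')-p_x(z')|=O(\rho^{m+1}).$$
This holds for all $z'\in B(z(x),c\rho)$ outside a set of measure $o(\rho^k)$. By Theorem 7.1.1, some $C^{m+1}$ submanifold has positive measure. Its translates complete the induction.

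Finally, fix a $C^1$ graph $g$ of positive measure. For each $m$ it agrees with a $C^m$ function $g_m$ outside a set of arbitrarily small measure. So there is a set of positive measure on which $g=g_m$ for all $m$. At its density points the jets of the $g_m$ are compatible. Whitney's extension theorem, applied to a compact set of such points, gives a $C^\infty$ graph of positive measure. ∎

## Appendix A. Jets along leaves

### A.1. Tensor products

We consider measurable linear cocycles over $(Q,\nu)$ on which the generators and their inverses are bounded. Call such a cocycle *nonnegative* if it has no negative subbundle.

This property passes to extensions, and to quotients by subbundles of degree zero. The dual of a nonnegative cocycle of degree zero is nonnegative.

**Lemma A.1.1.** *If $V$ and $V'$ are nonnegative, then so is $V\otimes V'$.*

*Proof.* For a subspace $W\subset V(x)$, let $e_\omega(W)$ be the growth rate of its volume along $\omega$. In terms of the forward Oseledets filtration,
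$$e_\omega(W)=\lambda_1\dim W-\sum_i(\lambda_i-\lambda_{i+1})\dim\big(W\cap V^{\le\lambda_{i+1}}(\omega,x)\big).$$
So $e_x(W)=\int e_\omega(W)\,d\mathbb P$ is lower semicontinuous and submodular in $W$. It therefore has a minimum $e(x)$ and a largest minimizer $W(x)$.

We have $e_x(W)=\int e_{fx}(Df\,W)\,d\mu(f)$, and so $e(x)\ge\int e(fx)\,d\mu(f)$. Stationarity forces equality. It follows that $W(x)$ is invariant, with degree $e(x)$. Hence $e_x\ge0$ on all subspaces of $V(x)$. The same holds for $V'$.

Now fix $x$ and sample $\omega_1,\dots,\omega_N$ independently. The conditions $\dim(W\cap V^{\le\lambda})\ge j$ form a semialgebraic family. So the law of large numbers holds uniformly in $W$, by the Vapnik–Chervonenkis theorem. Thus $\frac1N\sum e_{\omega_i}(W)\ge-o(1)$ for all subspaces $W$ of $V(x)$ or of $V'(x)$.

Faltings and Wüstholz [FW94, Theorem 4.1] (see also [Tot96]) proved the following. For vector spaces in characteristic zero with $N$ real filtrations, the largest slope of a subspace is additive under tensor products.

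We apply this to the Oseledets filtrations with weights $-\lambda_i$. The Oseledets filtration of $V\otimes V'$ is the tensor product filtration. So $\frac1N\sum e_{\omega_i}\ge-o(1)$ on all subspaces of $(V\otimes V')(x)$. Letting $N\to\infty$ gives $e_x\ge0$ there, which proves the lemma. ∎

### A.2. Proof of Proposition 2.1.2

Let $Q_0=Q$, and let $Q_{j+1}$ be the Grassmann bundle of $k$-planes in $TQ_j$. These are closed manifolds with smooth $\Gamma$-actions. Taking iterated tangent planes embeds the space of $m$-jets of submanifolds smoothly in $Q_m$. So $J$ lifts $\nu$ to an invariant ergodic measure $\nu_j$ on $Q_j$, for each $j\le m$.

For $j<m$, the jet $J$ determines an invariant subbundle $\mathcal Z_j\subset TQ_j$ over $\nu_j$, which projects isomorphically onto $\mathcal Z$. There is an exact sequence
$$0\to\mathcal Z_j^*\otimes(TQ_j/\mathcal Z_j)\to TQ_{j+1}\to TQ_j\to0 .$$
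By induction and Lemma A.1.1, $TQ_m$ is nonnegative. So Theorem 2.1.1 applies to $\nu_m$, and gives smooth stable leaves $\mathcal L'$ in $Q_m$.

The projection $\pi\colon Q_m\to Q$ maps $\mathcal L'$ into $\mathcal L^s$. By ergodicity, $\pi|_{\mathcal L'}$ has the same rank at a.e. point. That rank is then maximal, and so locally constant near a typical point. The map is injective on a conull set, because $\nu_m$ is carried by the graph of $J$. It is therefore an immersion near a typical point.

The two skew products are isomorphic over $\Omega$, so they have the same fiber entropy. By Theorem 2.1.1(4), the sums of the exponents on $T\mathcal L'$ and on $T\mathcal L^s$ agree. All of these exponents are negative, so the two leaves have the same dimension.

Thus $\pi\colon\mathcal L'\to\mathcal L^s$ is a local diffeomorphism at $J(x)$. Its local inverse is the required smooth map. The argument for unstable leaves is the same. ∎
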